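\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[centering]{geometry}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\newcommand{\les}{\leqslant}
\newcommand{\ges}{\geqslant}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Multiplicative functions and the Thue-Morse sequence]{Independence of multiplicative functions and the Thue-Morse sequence along Piatetski-Shapiro numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $t(n)$ be the Thue-Morse sequence and let $c>1$ be any real number. We prove that blocks of consecutive terms of $t(\floor{n^c})$ are asymptotically independent of every product $g_1(n+h_1)\cdots g_k(n+h_k)$ of multiplicative functions bounded by one. For the weights $1$, $\mu(n)$ and $\Lambda(n)$ we obtain a power saving. In particular, $t(\floor{n^c})$ is normal and independent of the M\"obius function. This extends a theorem of Shubin, which treats one term, one factor $\mu(n)$ and $1<c<2$.
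\end{abstract}

\maketitle

\section{Introduction}

Let $s(n)$ be the number of ones in the binary expansion of $n$. Its parity $t(n)\in\{0,1\}$ is the Thue-Morse sequence, the standard example of an automatic sequence. Mauduit and Rivat \cite{MR10} proved a prime number theorem for $t(n)$, and M\"ullner \cite{Mul} proved that all automatic sequences are orthogonal to the M\"obius function. Sarnak's conjecture predicts such orthogonality for every \textit{deterministic} sequence. This is a bounded sequence $f$ such that, for each $\eps>0$, the blocks $(f(n+1),\dots,f(n+L))$ can be covered by $e^{o(L)}$ balls of radius $\eps$ in the maximum norm.

The subsequences $t(\floor{n^c})$ are far from deterministic. They are known to be \textit{normal}, that is, to contain each word of length $L$ with frequency $2^{-L}$, for $1<c<3/2$ (M\"ullner and Spiegelhofer \cite{MSp}) and for $c=2$ (Drmota, Mauduit and Rivat \cite{DMR}, after \cite{MR09}). Spiegelhofer found the frequencies of single letters for $1<c<2$ \cite{Sp20} and for $c=3$ \cite{Sp23}. M\"ullner and Shubin \cite{MSh} list the single letter problem as open for non-integer $c>2$. They also report a recent preprint, which we have not seen, claiming its solution for integer polynomials. The estimate
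\begin{equation}\label{old}
\sum_{n\les N}\mu(n)t(\floor{n^c})=o(N)
\end{equation}
is due to Drmota, Mauduit, Rivat and Spiegelhofer \cite{DMRS} for $c=2$ and to Shubin \cite{Shu} for $1<c<2$. For related results on synchronizing sequences and on squares of primes see \cite{DDMSS,DR}.

Formula \eqref{old} says that two sequences are uncorrelated. We show that they are independent, for every real $c>1$, integer or not. Fix a finite nonempty set $\mathcal B$ of nonnegative integers and put
$$
u(n)=(-1)^{t(\floor{n^c})},\qquad U(n)=\prod_{b\in\mathcal B}u(n+b).
$$

\begin{theorem}\label{thm1}
Let $c>1$ be real, let $k\ges1$, $A_j\ges1$ and $B_j\ges0$ be integers, and let $f$ be a deterministic sequence. Then
$$
\sum_{n\les N}g_1(A_1n+B_1)\cdots g_k(A_kn+B_k)f(n)U(n)=o(N),
$$
uniformly over all multiplicative functions $g_1,\dots,g_k$ with $|g_j|\les1$.
\end{theorem}

\begin{theorem}\label{thm2}
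For every real $c>1$ there is $\eta=\eta(c,\mathcal B)>0$ such that
$$
\Bigl|\sum_{n\les N}U(n)\Bigr|+\Bigl|\sum_{n\les N}\mu(n)U(n)\Bigr|+\Bigl|\sum_{n\les N}\Lambda(n)U(n)\Bigr|\ll N^{1-\eta}.
$$
\end{theorem}

Let $\mathcal P$ be the set of positions at which a given word of length $L$ begins in $t(\floor{n^c})$. Its indicator is $2^{-L}$ plus a linear combination of functions $U$. Since $\mu$ and $\mu^2$ are multiplicative, Theorem~\ref{thm1} gives, for any function $F$ on $\{-1,0,1\}^k$,
$$
\sum_{n\les N,\ n\in\mathcal P}F\bigl(\mu(n+1),\dots,\mu(n+k)\bigr)
=2^{-L}\sum_{n\les N}F\bigl(\mu(n+1),\dots,\mu(n+k)\bigr)+o(N).
$$
It also shows that $g(n)u(n)$ is normal for every multiplicative $g:\N\to\{\pm1\}$, such as the Liouville function. By Theorem~\ref{thm2}, the set $\mathcal P$ has density $2^{-L}$ in the integers and in the primes, with power savings.

The range $c>1$ is the largest possible, because $u(n)u(n+1)$ has mean $-1/3$ for $c=1$ and mean $1$ for $0<c<1$. Our exponent $\eta$ is extremely small, and we give no rate in Theorem~\ref{thm1}. We neither use nor prove any case of the Chowla and Elliott conjectures, which concern the sums without $U$.

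\subsection{Sketch of the proof}

The proof of \eqref{old} in \cite{Shu} starts from the criterion of Daboussi, K\'atai and Bourgain--Sarnak--Ziegler \cite{Kat,BSZ}, which removes one multiplicative factor. The following criterion removes any number of them.

\begin{proposition}\label{prop1}
Let $u:\N\to\{\pm1\}$ be any sequence and let $P_0\ges1$. Suppose that
$$
\sum_{n\les N}\prod_{j=1}^r u\Bigl(\frac{R}{m_j}n+i_j\Bigr)=o(N)
$$
whenever $r\ges1$, the $(m_j,i_j)$ are distinct pairs of positive integers, no $m_j$ has a prime factor $\les P_0$, and $R\ges1$ is a common multiple of the $m_j$. Then the conclusion of Theorem~\ref{thm1} holds for $u$.
\end{proposition}

Dilating a correlation and applying Hoeffding's inequality is a device taken from Tao \cite{Tao}. We combine it with the theorem of Erd\H os \cite{Erd} that few integers have a divisor in $(M,2M]$. All dilations then have the same size, so no logarithmic averaging is needed.

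To estimate digital sums we remove blocks of digits by the Cauchy inequality, each along a direction in which it is constant, until a Gowers norm remains. For linear arguments this is Spiegelhofer's method \cite{Sp20}, used also in \cite{Shu,Sp23}. The next proposition supplies such directions in any degree. A \textit{string of length $l$} is a sequence $R,2R,\dots,2^{l-1}R$ of real polynomials. A real number $\theta$ is \textit{$Y$-generic} if $\norm{k\theta}\ges Y^{-1/2}$ for all integers $1\les k\les Y^{1/8}$.

\begin{proposition}\label{prop2}
For all integers $A,D\ges1$ there are $K\ges1$ and $0<\delta_1\les1/16$ such that the following holds for large $H$ and $Y=H^{\delta_1}$. Let $\mathcal R\subset\R[x]$ be a nonempty union of at most $A$ strings of degree at most $D$ and length at most $A\log_2H$. Let $\Theta$ be a set of at most $Y^{1/4}$ real numbers. Assume that
\begin{equation}\label{indep}
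\norm{k\theta+k'\lambda}\ges H^{-1/2}\qquad(k,k'\in\Z,\ 1\les k\les H^{1/8},\ |k'|\les H^{1/8})
\end{equation}
whenever $\theta\in\Theta$ and $\lambda$ is the coefficient of $x^D$ in a member of $\mathcal R$. Then there is a random map $x(y)=x_0+q_1y_1+\dots+q_Ky_K$ from $[Y]^K$ to $[H]$, with integer coefficients, such that:
\begin{itemize}
\item[(a)] for an independent uniform $y\in[Y]^K$, the distribution of $x(y)$ is within $O(1/Y)$ of uniform in total variation;
\item[(b)] $\theta q_a^D$ is $Y$-generic for all $\theta\in\Theta$ and $a\les K$;
\item[(c)] for each $R\in\mathcal R$ there is an $a$ such that $\norm{R(x(y))-R(x(y'))}\ll1/Y$ whenever $y$ and $y'$ differ only in the coordinate $a$.
\end{itemize}
The implied constants depend only on $A$ and $D$.
\end{proposition}

We lower degrees by passing to progressions, as in \cite{Gow}, and the order of the induction resembles that of \cite{Ber}. Part (b) ensures that a chosen short block of digits keeps moving in every direction. This leads to our main estimate.

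\begin{proposition}\label{prop3}
Let $c>1$ be real. Below, $I$ denotes an interval.
\begin{itemize}
\item[(i)] Let $(a_j,b_j)$, $1\les j\les r$, be distinct pairs of integers with $a_j\ges1$, $b_j\ges0$, where $r\ges1$. If $(a_i/a_j)^c\notin2^{\Z}$ whenever $a_i\ne a_j$, then
$$
\sum_{n\les N}\prod_{j=1}^ru(a_jn+b_j)=o(N).
$$
\item[(ii)] There is $0<\eta_1\les1/4$ such that for all $m\ges1$ and $I\subset(N,2N]$,
$$
\sum_{n\in I,\ m\mid n}U(n)\ll mN^{1-\eta_1}.
$$
\item[(iii)] For each $0<\delta\les1/4$ there is $\eta_2>0$ such that for $N^\delta\les M\les N^{1/2}$ and $X=N/M$,
$$
\sum_{m,m'\sim M}\ \max_{I\subset(X,2X]}\Bigl|\sum_{n\in I}U(mn)U(m'n)\Bigr|\ll M^2XN^{-\eta_2}.
$$
\end{itemize}
\end{proposition}

\subsection{Plan of the paper}

Section~\ref{s2} derives both theorems from the propositions. Sections~\ref{s3} and~\ref{s4} contain the proofs of Propositions~\ref{prop1} and~\ref{prop2}. Proposition~\ref{prop3} occupies Sections~\ref{s5}--\ref{s8}.

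\subsection{Notation}

We write $e(x)=e^{2\pi ix}$ and $[Y]=\{1,\dots,\floor Y\}$, and $n\sim X$ means $X<n\les2X$. The fractional part of $x$ is $\{x\}$, its distance to $\Z$ is $\norm x$, and $|k|$ is the maximum norm of a vector $k$. The symbol $\E$ denotes an average.

The box norm of a real function $F$ on $[Y]^K$ is given by
$$
\norm F_\square^{2^K}=\E_{y^0,y^1\in[Y]^K}\prod_{\omega\in\{0,1\}^K}F(y^\omega),\qquad y^\omega=(y_1^{\omega_1},\dots,y_K^{\omega_K}).
$$
We use two standard consequences of the Cauchy inequality \cite[Appendix~B]{GT10}. If $|F_a|\les1$ and $F_a$ does not depend on $y_a$, then
\begin{equation}\label{box1}
\bigl|\E_yF(y)F_1(y)\cdots F_K(y)\bigr|\les\norm F_\square.
\end{equation}
For any real functions $F_\omega$,
\begin{equation}\label{box2}
\Bigl|\E_{y^0,y^1}\prod_\omega F_\omega(y^\omega)\Bigr|\les\prod_\omega\norm{F_\omega}_\square\les\E_\omega\norm{F_\omega}_\square^{2^K}.
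\end{equation}

\section{Proof of Theorems~\ref{thm1} and~\ref{thm2}}\label{s2}

The positive rationals $x$ with $x^c\in2^\Z$ form a subgroup of $2^{\Z/c}$. This subgroup is cyclic, so its elements involve only finitely many primes. Let $P_0$ exceed these primes. If $m\ne m'$ have no prime factor $\les P_0$, then $(m/m')^c\notin2^\Z$. Thus Proposition~\ref{prop3}(i) verifies the hypothesis of Proposition~\ref{prop1}, and Theorem~\ref{thm1} follows.

For Theorem~\ref{thm2} we write $x$ for the length of the sums. The first sum is covered by Proposition~\ref{prop3}(ii) with $m=1$. For the other two, put $\delta=\eta_1/8$ and apply Vaughan's identities for $\Lambda$ and $\mu$ \cite[Section~13.4]{IK} with both parameters equal to $x^\delta$. Up to $O(x^\delta)$, we obtain a bounded number of sums
$$
\sum_{m\les x^{2\delta}}\alpha_m\sum_{n\les x/m}(\log n)^iU(mn)\quad(i=0,1),\qquad
\sum_{\substack{m,n>x^\delta\\ mn\les x}}\alpha_m\beta_nU(mn),
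$$
with coefficients $O(x^\eps)$. By Proposition~\ref{prop3}(ii) and partial summation, those of the first kind are $O(x^{1-\eta_1+4\delta+2\eps})$.

Split those of the second kind into $O(\log^2x)$ ranges $m\sim M$, $n\sim X$. By symmetry we may assume $x^\delta\les M\les X$. Then $N=MX\les x$ and $N^\delta\les M\les N^{1/2}$. The Cauchy inequality in $n$ and Proposition~\ref{prop3}(iii) bound each range by $O(x^{2\eps}N^{1-\eta_2/2})$. Taking $\eps$ small proves Theorem~\ref{thm2}.

\section{Proof of Proposition~\ref{prop1}}\label{s3}

Let $\Sigma$ be the sum in Theorem~\ref{thm1}. We may assume $|f|\les1$. We may also assume $|g_j|=1$. Indeed, replace each value $g_j(p^i)$, independently for all $j$ and $p^i$, by a random unimodular number with that mean. The expectation of the new sum is $\Sigma$, and our bound will be uniform. Implied constants in this section depend only on $k,A_j,B_j$.

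Fix $0<\eps<1/2$ and $P>\max(2,P_0,A_1,\dots,A_k)$ with $(\log P)/P\les\eps$. For large $M$ let $\mathcal M$ be the set of $m\sim M$ without prime factors $\les P$. Then
$$
|\mathcal M|\gg\frac M{\log P},\qquad \mathcal L:=\sum_{m\in\mathcal M}\frac1m\gg\frac1{\log P},\qquad
\sum_{m\in\mathcal M}\sum_{p\mid m}\frac1p\ll\frac MP\ll\eps|\mathcal M|.
$$
Let $\mathcal V$ be the set of all multiples of elements of $\mathcal M$, and let $d_M$ be its density. By \cite{Erd}, the density of the integers with a divisor in $(M,2M]$ tends to zero. Hence $d_M\to0$ as $M\to\infty$.

Put $\chi_m=\prod_j\overline{g_j(m)}$. For $N\ges2M$, all but $O(N\sum_{p\mid m}1/p)$ integers $n\les N$ have $\prod_j(A_jn+B_j)$ coprime to $m$. Therefore
$$
|\mathcal M|\Sigma=\sum_{m\in\mathcal M}\chi_m\sum_{n\les N}f(n)U(n)\prod_jg_j\bigl(m(A_jn+B_j)\bigr)+O(\eps|\mathcal M|N).
$$
Let $R$ be a large common multiple of $\mathcal M$. Let $\mathcal E$ be the set of pairs $(m,i)$ with $m\in\mathcal M$ and $i\in[R/m]$, so that $|\mathcal E|=R\mathcal L$. Writing $n=Ry/m+i$, we get
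\begin{equation}\label{dil}
|\mathcal M|\Sigma=\sum_{0\les y\les2MN/R}\ \sum_{(m,i)\in\mathcal E}c_{m,i}(y)\xi_{m,i}(y)+O(\eps|\mathcal M|N+R),
\end{equation}
where $\xi_{m,i}(y)=U(Ry/m+i)$ and
$$
c_{m,i}(y)=\chi_m\mathbf 1_{R(y+1)\les mN}\,f(Ry/m+i)\prod_jg_j\bigl(A_jRy+m(A_ji+B_j)\bigr).
$$

The vector $(c_{m,i}(y))$ is determined up to $O(\eps)$ by the following data, each known up to $\eps$: the $|\mathcal M|$ numbers $\chi_m\mathbf 1_{R(y+1)\les mN}$; one block of $f$ of length $R/m$ for each $m$; and the values $g_j(A_jRy+v)$ for $v\in\mathcal V\cap[(A_j+B_j)R]$. Since $\mathcal V$ has period $R$, there are $O(d_MR)$ values of the last kind. So the vector lies within $O(\eps)$ of a finite set $\mathcal F$ of vectors with entries bounded by one. This set is independent of $y$, $N$ and the $g_j$, and
$$
\log|\mathcal F|\ll d_MR\log(1/\eps)+o(R)\qquad(R\to\infty).
$$
Choose $M$, and then $R$, so large that $4|\mathcal F|\exp(-\eps^2R\mathcal L/4)\les\eps$.

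Consider a nonempty product of distinct $\xi_{m,i}(y)$. Take an $m$ that occurs in it and the largest corresponding $i$. The factor $u(Ry/m+i+\max\mathcal B)$ then appears exactly once, so by hypothesis the product has mean zero in $y$. Hence the $\xi_{m,i}(y)$ are asymptotically independent uniform signs as $N\to\infty$. For such signs and a fixed $(c_{m,i})\in\mathcal F$, Hoeffding's inequality bounds the probability of $|\sum c_{m,i}\xi_{m,i}|>\eps|\mathcal E|$ by $4\exp(-\eps^2|\mathcal E|/4)$.

By the union bound over $\mathcal F$, for large $N$ the inner sum in \eqref{dil} is $O(\eps R\mathcal L)$ for all but a proportion $2\eps$ of the $y$. It is always at most $R\mathcal L$. Since $M\mathcal L\les|\mathcal M|$, we obtain $\Sigma\ll\eps N$ for large $N$, as required.

\section{Proof of Proposition~\ref{prop2}}\label{s4}

We use Weyl's inequality in the following form \cite[Lemma~4.4]{GT12}.

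\begin{lemma}\label{weyl}
For each $d\ges1$ there is $\nu>0$ with the following property. Let $f$ be a real polynomial of degree at most $d$, and let $\beta$ be its coefficient of $y^d$. If $\norm{q\beta}\ges\Omega Y^{-d}$ for $1\les q\les\Omega$, then the mean of $e(f(y))$ over any interval of $\asymp Y$ integers is $O(\Omega^{-\nu})$.
\end{lemma}

We recall a classical consequence. For $0<\eps\les1/2$, $1\les d\les D$ and real $\lambda_1,\dots,\lambda_J$,
\begin{equation}\label{rec}
\text{there is }p\in[\eps^{-C}]\text{ with }\max_j\norm{\lambda_jp^d}\les\eps,\qquad C=C(D,J).
\end{equation}
If this failed for $J=1$, the Erd\H os--Tur\'an inequality and Lemma~\ref{weyl} would give $q\les\eps^{-O(1)}$ with $\norm{q\lambda_1}\les\eps^{C-O(1)}$, and then $p=q$ would work. For general $J$, put $C'=C(D,J-1)$ and choose $p_1$ with $\norm{\lambda_1p_1^d}\les\eps^{1+dC'}$. Then choose $p_2\les\eps^{-C'}$ for the numbers $\lambda_jp_1^d$, $j\ges2$, and take $p=p_1p_2$.

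\begin{lemma}\label{select}
For all $D,J\ges1$ there is $0<\delta_0\les1/16$ such that the following holds for large $Y$ and $Y_1=Y^{\delta_0}$. Let $1\les d\les D$, let $\lambda_1,\dots,\lambda_J$ be real, and let $\Theta$ consist of at most $Y_1^{1/4}$ numbers, all $Y$-generic. If $d=D$, assume that $\lambda_j=0$ for $j\ges2$ and that \eqref{indep} holds for $\lambda=\lambda_1$ with $Y$ in place of $H$. Then there is $p\in[Y^{3/4}]$ such that $\norm{\lambda_jp^d}\les Y_1^{-D-2}$ for all $j$, and $\theta p^D$ is $Y_1$-generic for all $\theta\in\Theta$.
\end{lemma}

\begin{proof}
The function $\chi_\eps(x)=\max(0,1-\norm x/\eps)$ has mean $\eps$. Its Fourier coefficients are nonnegative, have sum $1$, and are $O(\eps^{-1}h^{-2})$. Put
$$
\eps=Y_1^{-D-2},\qquad\eps'=2Y_1^{-1/2},\qquad w(p)=\prod_j\chi_\eps(\lambda_jp^d),
$$
and let $\E$ be the average over $p\in[Y^{3/4}]$. Let $P=(\eps/2)^{-C}$. By \eqref{rec}, for each $p_1\les Y^{3/4}/P$ there is $p_2\les P$ with $w(p_1p_2)\ges2^{-J}$. Each product arises at most $P$ times, so $\E w\gg\eps^{2C}$.

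Let $\theta\in\Theta$ and $1\les k\les Y_1^{1/8}$. Expand each factor of $w(p)(\chi_{\eps'}(k\theta p^D)-\eps')$ in its Fourier series, truncated at $Y^{1/32}$. In every term the coefficient of $p^D$ is $hk\theta$ if $d<D$, and $hk\theta+h'\lambda_1$ if $d=D$. Here $h\ne0$ and $|hk|,|h'|\les Y^{1/16}$. Lemma~\ref{weyl} applies with $\Omega=Y^{1/16}$ and gives
$$
\E\,w(p)\chi_{\eps'}(k\theta p^D)=\eps'\E w+O\bigl(\eps^{-1}Y^{-1/32}+Y^{-\nu/16}\bigr)\les2\eps'\E w,
$$
provided $\delta_0$ is small. There are at most $Y_1^{3/8}$ pairs $(\theta,k)$, so the sum over them is less than $\frac12\E w$. Hence some $p$ has $w(p)>0$ and $\chi_{\eps'}(k\theta p^D)<1/2$ for all the pairs. This $p$ has the required properties.
\end{proof}

We construct the map of Proposition~\ref{prop2} in steps. At each step we have values of $K$ and $Y$, a random map satisfying (a) and (b), and labels $d_1,\dots,d_K\in\{0,\dots,D\}$. The set $\mathcal R$ is cut into $O(1)$ strings, each assigned to a variable. For a string $R,\dots,2^{l-1}R$ assigned to $y_a$ there is a real polynomial $\tilde R(y)$, of total degree at most $D$ and of degree at most $d_a$ in $y_a$, such that
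\begin{equation}\label{inv}
\norm{2^i(R(x(y))-\tilde R(y))}\ll1/Y\qquad(0\les i<l,\ y\in[Y]^K).
\end{equation}
We start with $K=1$, $Y=H$, $x(y)=y$ and $d_1=D$. Here (b) is the case $k'=0$ of \eqref{indep}.

Suppose that the largest label is $d=d_a\ges1$. Take $Y_1$ from Lemma~\ref{select} with $J=(D+1)^K$. Cut the strings assigned to $y_a$ into $n_0$ pieces of length at most $\log_2Y_1$. Allowing empty pieces, we may take $n_0$ to depend only on $A$, $D$ and the number of the step. The piece with index $h\in[n_0]$ satisfies \eqref{inv} with a polynomial $\tilde R_h$ of the form $2^i\tilde R$; for an empty piece put $\tilde R_h=0$. Choose $(t_1,\dots,t_K)$ uniformly in $[Y-Y^{7/8}]^K$ and substitute
$$
y_b=t_b+p_by_b'\quad(b\ne a),\qquad y_a=t_a+\sum_{h\les n_0}p_h'z_h,
$$
where the new variables $y_b'$ and $z_h$ range over $[Y_1]$.

The integers $p_b,p_h'\les Y^{3/4}$ are chosen as follows. First, for $b\ne a$, apply Lemma~\ref{select} to the set $q_b^D\Theta$ with all $\lambda_j=0$. This gives $p_b$, independent of $t$. The coefficient of $y_a^d$ in $\tilde R_h$ now becomes a polynomial $C_h(y')$. It has at most $J$ coefficients, and they do not depend on $t_a$. Apply Lemma~\ref{select} to these coefficients and the set $q_a^D\Theta$ to get $p_h'$, independent of $t_a$. The case $d=D$ occurs only in the first step. There $C_h$ is a constant, and the extra hypothesis of the lemma is \eqref{indep}.

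The new map satisfies (b) with $Y_1$ by construction. The substituted point lies in $[Y]^K$, because $n_0Y^{3/4}Y_1\les Y^{7/8}$. For fixed values of the new variables, the map $t\mapsto y$ is injective: one first recovers the $t_b$ with $b\ne a$, and then $t_a$. Its image is therefore a proportion $1-O(Y^{-1/8})$ of $[Y]^K$, and (a) is preserved.

The variable $y_b'$ inherits the label and the strings of $y_b$. The variable $z_h$ receives the piece $h$ and the label $d-1$. To justify this, note that $\tilde R_h$ has degree at most $d$ in $z_h$, and that its part of degree $d$ is $(p_h')^dC_h(y')z_h^d$. For $2^i\les Y_1$ we have
$$
\norm{2^i(p_h')^dC_h(y')z_h^d}\les Y_1\cdot JY_1^{-D-2}\cdot Y_1^D=J/Y_1.
$$
Deleting this part preserves \eqref{inv}, with $Y_1$ in place of $Y$.

Each step replaces one variable of largest label by finitely many of smaller label. So all labels become zero after a number of steps depending only on $A$ and $D$, and then \eqref{inv} gives (c). The final $Y$ is $H^{\delta_1}$ with $\delta_1=\delta_1(A,D)$. It is the smallest scale used, so the assumption on $|\Theta|$ suffices at every step. This proves Proposition~\ref{prop2}.

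\section{Proof of Proposition~\ref{prop3}: exponential sums}\label{s5}

We treat the three parts together, as statements about $\prod_{j\les r}u(a_jn+b_j)$ with $n\sim X$.

\textit{Case A} covers (i) and (ii); in (ii) all $a_j=1$ and $b_j$ runs over $\mathcal B$. Put $X=N$, $\delta=1/4$ and
$$
\sigma_j=b_j/a_j,\qquad\mathcal C=\{j:\sigma_j=\sigma_1,\ (a_j/a_1)^c\in\Q\},\qquad\gamma_j=\gamma_0a_j^c.
$$
Here $\gamma_0>0$ is chosen so that $\gamma_j\in\N$ for $j\in\mathcal C$, with $\gamma_0=1$ if all $a_j^c$ are integers.

\textit{Case B} covers (iii). The forms are $mn+b$ and $m'n+b$ with $b\in\mathcal B$, and the first one contains $m$. Put $\sigma_j=b_j$, $\mathcal C=\{1\}$ and $\gamma_0=1$. Let $\gamma_j=1$ for the forms with $m$, and $\gamma_j=0$ for the forms with $m'$.

In both cases the $\gamma_j$ with $j\in\mathcal C$ are positive integers with distinct odd parts. Write $\gamma=(\gamma_1,\dots,\gamma_r)$; this is an integer vector if $c\in\Z$. Define
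$$
(D,\Delta,i_0)=\begin{cases}\bigl(\lceil4c\rceil,\ N^{c/(D+1/2)},\ 0\bigr),&c\notin\Z,\\ \bigl(c,\ N^{1/4},\ \floor{\tfrac\delta4\log_2N}\bigr),&c\in\Z.\end{cases}
$$
Then $N^{1/6}\les\Delta\les N^{1/4}$, and $V:=X/\Delta\ges N^{1/4}$. Unless stated otherwise, $\E$ without a subscript now denotes the average over $n\sim X$ and $v\sim V$, and in case B also over $m,m'\sim M$.

We use parameters $Q=N^\kappa$, $H=2^\ell$ and $W$, where $W\ges2$ is also a power of two. The number $H$ is comparable to a small fixed power of $Q$, and $W$ is at most a small power of $H$. In (i), $W$ is fixed and $N$ is large in terms of $W$. In (ii) and (iii), $W$ is comparable to a fixed power of $N$. The order of these choices is recorded in Section~\ref{s8}. Our goal is
\begin{equation}\label{goal}
S_0:=\E\Bigl|\E_{x\in[H]}\prod_{j\les r}u\bigl(a_j(n+vx)+b_j\bigr)\Bigr|\ll W^{-\eta_0},
\end{equation}
where $\eta_0>0$ and the implied constant do not depend on $N$ or $W$.

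Let $P=(P_1,\dots,P_r)$ be given by
$$
P_j(x)=\sum_{d=0}^DP_{j,d}x^d,\qquad P_{j,d}=2^{-i_0}\binom cd(a_jv)^d(a_jn+b_j)^{c-d},
$$
and let $\alpha=(P_{j,D})_{j\les r}$ be its vector of leading coefficients. For $x\in[H]$,
\begin{equation}\label{taylor}
2^{-i_0}\bigl(a_j(n+vx)+b_j\bigr)^c=P_j(x)+O(N^{-1/20}).
\end{equation}
Indeed, the error vanishes if $c\in\Z$. Otherwise it is $\ll N^c(H/\Delta)^{D+1}=H^{D+1}\Delta^{-1/2}$.

The next lemma is van der Corput's derivative test \cite[Theorems~5.9 and~5.13]{Tit}, applied with the least $k\ges2$ such that $FY^{-k}\les Y^{-1/2}$.

\begin{lemma}\label{vdc}
For each $0<\eps<1$ there are $k_0$ and $\nu>0$ with the following property. If $Y^\eps\les F\les Y^{1/\eps}$ and a smooth real function $f$ satisfies $|f^{(k)}|\asymp FY^{-k}$ on $[Y,2Y]$ for $2\les k\les k_0$, then $\E_{y\sim Y}e(f(y))\ll Y^{-\nu}$.
\end{lemma}

\begin{lemma}\label{exp}
If $\kappa>0$ is small enough and $H^2\les Q$, then $\E e(\varphi)\ll1/Q$ for each of the following phases. All coefficients $k$, $k'$, $h$ and exponents $t$, $i$ are integral, and $1\les2^t\les Q$.
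\begin{itemize}
\item[(a)] $\varphi=2^{-t}\sum_{j,d}k_{j,d}P_{j,d}$, where $|k_{j,d}|\les Q$ and $\xi_0=\sum_jk_{j,0}\gamma_j$ satisfies $|\xi_0|\ges1/Q$.
\item[(b)] $\varphi=2^{-t}\sum_{j:\gamma_j\ne0}k_jP_{j,0}$, where $|k_j|\les Q$, $\sum_jk_j\gamma_j=0$, and $\xi_1=\sum_jk_j\gamma_j\sigma_j$ satisfies $|\xi_1|\ges1/Q$.
\item[(c)] $\varphi=h(2^{-t}k\cdot\alpha+2^{-i}k'\alpha_j)$, where $k\in\Z^r$, $\max(|k|,|k'|,2^t)\les H^{1/4}$, $|k\cdot\gamma|\ges H^{-1/4}$, $1\les h\les H$, $i>-i_0$ and $|i|>\ell$.
\end{itemize}
\end{lemma}

\begin{proof}
It suffices to save a power of $N$ that is independent of $\kappa$ once $\kappa$ is small. In (c) put $\xi=2^{-t}k\cdot\gamma+2^{-i}k'\gamma_j$. If $i>\ell$, the first term dominates, and $1/Q\ll|h\xi|\ll Q$.

Let $c\notin\Z$, so that $i>\ell$ in (c). In case A we sum over $n$ and put $z=n$. In case B we sum over $m$ and put $z=mn$. The terms with $\gamma_j=0$ are constant in this summation. The others are
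$$
P_{j,d}=\gamma_jF_d\cdot(1+\sigma_j/z)^{c-d},\qquad F_d=\gamma_0^{-1}\binom cd(v/n)^dz^c.
$$
Here $F_d$ is a monomial with non-integer exponent in the summation variable, and $|F_d|\asymp N^c\Delta^{-d}$. The main terms of the three phases are
$$
2^{-t}\xi_0F_0,\qquad2^{-t}c\,\xi_1F_0/z,\qquad h\xi F_D.
$$
Their sizes are $\gg N^c/Q^2$, $\gg N^{c-1}/Q^2$ and $\gg\Delta^{1/2}/Q$, and all are $O(QN^c)$. The derivatives of the remaining terms are smaller by a factor $O(Q^3/\Delta)$. The summation has length $\gg N^\delta$, so Lemma~\ref{vdc} applies.

Let $c\in\Z$. View $\varphi$ as a polynomial in $n$ of degree at most $c$ in (a), in $n$ of degree at most $c-1$ in (b), and in $v$ of degree at most $c$ in (c). In case A its top coefficient is, respectively,
$$
\beta=2^{-i_0-t}\xi_0,\qquad\beta=2^{-i_0-t}c\,\xi_1,\qquad\beta=2^{-i_0}h\xi.
$$
We claim that $\norm{q\beta}\ges N^{-\delta/2}$ for $1\les q\les N^{\delta/8}$. This follows from $Q^{-2}\ll2^{i_0}|\beta|\ll Q$, except in (c) with $i<-\ell$. There $2^t\xi$ is an integer congruent to $k\cdot\gamma$ modulo $H$, so it is not divisible by $H$. Since $qhH<2^{i_0}$, the number $q\beta$ is a multiple of $2^{-i_0-t}$ and not an integer. This proves the claim, and Lemma~\ref{weyl} finishes case A.

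In case B the top coefficient is a polynomial $\beta(m)$ in $m$ of positive degree, with leading coefficient $\beta$. Let $\Omega$ be a small power of $N$, depending on $c$ and $\delta$. By the claim, Lemma~\ref{weyl} in $m$ and the Erd\H os--Tur\'an inequality, the proportion of $m$ with $\norm{q\beta(m)}<\Omega^{-2}$ is $O(\Omega^{-2})$ for each $q\les\Omega$. Outside a proportion $O(1/\Omega)$ of the $m$, Lemma~\ref{weyl} in $n$ or $v$ now gives the bound $O(\Omega^{-\nu})$.
\end{proof}

\begin{lemma}\label{bdry}
There is an integer $C_0=C_0(c)\ges2$ such that for all integers $i\ges0$ and all $2\les L\les N^{1/2}$,
$$
\#\bigl\{n\sim N:\{n^c/2^i\}>1-1/L\bigr\}\ll NL^{-2/C_0}.
$$
\end{lemma}

\begin{proof}
Put $F=N^c/2^i$. The set is empty unless $F\gg1$. If $F\les N^{1/2}$, it lies in $O(F)$ intervals of length $O(N/(FL))$, which suffices. Let $F>N^{1/2}$. For $c\notin\Z$ use the Erd\H os--Tur\'an inequality and Lemma~\ref{vdc}. For $c\in\Z$ the set is empty unless $2^i>L$. In that case $\norm{qh/2^i}\ges2^{-i}\ges N^{1/2-c}$ for $1\les q,h\les L^{1/3}$, and we use Lemma~\ref{weyl} with $\Omega=L^{1/3}$ instead.
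\end{proof}

We shall use exponential sums mainly through the following invariance principle.

\begin{lemma}\label{flow}
Let $\mathbf z$ be a random vector in $\R^d$, let $\mathbf v\in\R^d$, $L\ges2$, $1\les\Pi\les L$ and $C=4d+2$. Suppose that $\E e(k\cdot\mathbf z/\Pi)\ll L^{-C}$ for all $k\in\Z^d$ with $|k|\les L^C$ and $|k\cdot\mathbf v|\ges L^{-C}$. Let $F$ be bounded by one, $\Pi$-periodic in each variable and $O(L)$-Lipschitz. Then for $|w|\les L$,
$$
\E F(\mathbf z+w\mathbf v)=\E F(\mathbf z)+O(1/L).
$$
\end{lemma}

\begin{proof}
Replace $F$ by its Fej\'er mean of order $L^4$, with error $O(\Pi L^{-3}\log L)=O(1/L)$. This leaves $O(L^{4d})$ frequencies with coefficients bounded by one. Each contributes $O(L^{-C})$ to the difference if $|k\cdot\mathbf v|\ges L^{-C}$, and $O(L^{1-C})$ otherwise.
\end{proof}

The conditions on $F$ are translation invariant, so the lemma can be applied to several vectors $\mathbf v$ in succession.

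\section{Proof of Proposition~\ref{prop3}: cutting of digits}\label{s6}

\subsection{Smoothing}
Let $i_1=\lceil2c\log_2N\rceil$. If $y$ is the left side of \eqref{taylor}, then
$$
u\bigl(a_j(n+vx)+b_j\bigr)=\prod_{-i_0<i\les i_1}(-1)^{\floor{2y/2^i}}.
$$
In this section $i$ always lies in this range. Put $L_i=(W+|i|)^{C_0}$. Let $\phi_i(y)$ be the continuous function that equals $(-1)^{\floor{2y}}$ when $\{2y\}\les1-1/L_i$ and is linear on the remaining intervals. It is $1$-periodic and $4L_i$-Lipschitz.

The integer $a_j(n+vx)+b_j$ lies in $(N,O(N)]$. It takes each value with probability $O(1/N)$ in case A, and $O(W^{1/2}/N)$ in case B by the divisor bound. Since $\sum_iL_i^{-2/C_0}\ll1/W$, Lemma~\ref{bdry} and \eqref{taylor} give
$$
S_0=\E\Bigl|\E_{x\in[H]}\prod_{j,i}\phi_i\bigl(P_j(x)/2^i\bigr)\Bigr|+O(W^{-1/2}).
$$

We split the product into three parts. Define $\rho$ by $2^\rho=W^{C_0+2}$, and for $z\in\R^r$ put
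$$
\Psi(y)=\prod_{1\les i\les\rho}\phi_i(y/2^i),\qquad G(z)=\prod_{j:\gamma_j\ne0}\Psi(z_j).
$$
Let $B(z)$ be the product of all factors $\phi_i(z_j/2^i)$ with $|i|\les\ell$ that do not occur in $G$. Finally, for any $r$-tuple $R$ of real polynomials of degree at most $D$, let
$$
\Phi_R(x)=\prod_j\prod_{|i|>\ell}\phi_i\bigl(R_j(x)/2^i\bigr).
$$
The product in $S_0$ is then $\Phi_P(x)B(P(x))G(P(x))$. For $w\in[W]$ we have
\begin{equation}\label{carry}
B(z+w\gamma)=B(z)+O(1/W).
\end{equation}
Indeed, the factors with $\gamma_j=0$ do not change. Factors with $i\les0$ occur only when $c\in\Z$, and they do not change because $\gamma$ is then integral. The others change by $O(\sum_{i>\rho}L_iW2^{-i})=O(1/W)$ in total. This is a form of the carry property of \cite{MR09,MR10}.

\subsection{Removing $B$}
Let $Z=W^{O(1)}$ be as in \eqref{Z} below, and put
$$
\Theta(\alpha)=\bigl\{2^{-\rho}k\cdot\alpha:\ k\in\Z^r,\ |k|\les Z,\ |k\cdot\gamma|\ges1/Z\bigr\}.
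$$
Write $R_{j,D}$ for the coefficient of $x^D$ in $R_j$. Let $d(\alpha,R)$ be the minimum of $\norm{k\theta+k'2^{-i}R_{j,D}}$ over $\theta\in\Theta(\alpha)$, $j\les r$, $|i|>\ell$ and the integers $k,k'$ in \eqref{indep}. Set
$$
\psi(\alpha,R)=\min\bigl(1,\max(0,H^{1/2}d(\alpha,R)-1)\bigr).
$$
For any $r$-tuple $P$ of polynomials of degree at most $D$, with coefficients $\alpha$ at $x^D$, define
$$
\mathcal N(P)=\sup_R\ \psi(\alpha,R)\,\bigl|\E_{x\in[H]}\Phi_R(x)B(P(x))G(P(x))\bigr|.
$$
By Lemma~\ref{exp}(c), the Erd\H os--Tur\'an inequality and the union bound, our random $P$ has $\psi(\alpha,P)=1$ except with probability $O(Z^rH^{1/4}H^{-1/2}\log N)=O(1/W)$. Hence $S_0\les\E\mathcal N(P)+O(W^{-1/2})$.

Because of the supremum over $R$, the function $\mathcal N$ is $H$-periodic in each of the $r(D+1)$ coefficients of $P$. It is $O(H^{D+2})$-Lipschitz, being a supremum of such functions. Apply Lemma~\ref{flow} to the vector of these coefficients, with $L=H^{D+2}$ and the direction that adds $\gamma$ to the constant terms. Its hypothesis holds by Lemma~\ref{exp}(a). We obtain
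\begin{equation}\label{step1}
S_0\les\E\,\E_{w\in[W]}\mathcal N(P+w\gamma)+O(W^{-1/2}).
\end{equation}

Fix $P$, and note that $P+w\gamma$ has the same $\alpha$. For each $w$ choose $R^w$ attaining $\mathcal N(P+w\gamma)$ to within $1/W$. By \eqref{carry}, there are $\epsilon_w\in\{0,\pm1\}$, with $\epsilon_w=0$ whenever $\psi(\alpha,R^w)=0$, such that
$$
\E_w\mathcal N(P+w\gamma)\les\E_xB(P(x))\,\E_w\epsilon_w\Phi_{R^w}(x)G(P(x)+w\gamma)+O(1/W).
$$
Put $g_{w,w'}(z)=G(z+w\gamma)G(z+w'\gamma)$. The Cauchy inequality in $x$ gives
\begin{equation}\label{step2}
\bigl(\E_w\mathcal N(P+w\gamma)\bigr)^2\ll\E_{w,w'}\bigl|\epsilon_w\epsilon_{w'}\E_x\Phi_{R^w}(x)\Phi_{R^{w'}}(x)g_{w,w'}(P(x))\bigr|+1/W.
\end{equation}

\subsection{Removing $\Phi$}
For a real function $g$ on $\R^r$ and $z\in\R^r$, let $I_K(g;z)$ be the $2^K$-th power of the box norm of
$$
(w_1,\dots,w_K)\mapsto g\bigl(z+(w_1+\dots+w_K)\gamma\bigr)\qquad\text{on }[W]^K.
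$$
Then $I_K\ges0$ and $\E_{w,w'}I_K(g_{w,w'};z)=I_{K+1}(G;z)$.

Fix $w,w'$ with $\epsilon_w\epsilon_{w'}\ne0$, and write $g=g_{w,w'}$. The polynomials $2^{-i}R_j^w$ and $2^{-i}R_j^{w'}$ with $|i|>\ell$ form at most $4r$ strings of length $O(\log N)=O(\log H)$. Together with $\Theta(\alpha)$ they satisfy \eqref{indep}, since both values of $\psi$ are positive. Take $K$, $Y$ and the random map $x(y)$ from Proposition~\ref{prop2}.

In each factor of $\Phi_{R^w}(x(y))\Phi_{R^{w'}}(x(y))$, replace the coordinate $y_a$ given by part (c) with $1$. The total error is $O(Y^{-1}\sum_iL_i)=O(1/W)$, and the result is a product $F_1\cdots F_K$ as in \eqref{box1}. Part (a), \eqref{box1} and H\"older's inequality yield
\begin{equation}\label{step3}
\bigl|\E_x\Phi_{R^w}(x)\Phi_{R^{w'}}(x)g(P(x))\bigr|^{2^K}\ll\E_{\rm map}\,\E_{y^0,y^1}\prod_\omega g\bigl(P(x(y^\omega))\bigr)+1/W.
\end{equation}

Fix the map, and regard $\mathbf z=(P(x(y^\omega)))_\omega\in\R^{r2^K}$ as a random vector depending on $y^0,y^1$. For $a\les K$ and $\epsilon\in\{0,1\}$, let $\mathbf v_{a,\epsilon}$ have $\omega$-component $\gamma$ if $\omega_a=\epsilon$, and $0$ otherwise. We check the hypothesis of Lemma~\ref{flow} for this vector, with $L=\Pi=2^\rho$ and $C=4r2^K+2$. Take
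\begin{equation}\label{Z}
Z=2^K2^{\rho C}.
\end{equation}
Let $(k_\omega)$ be a frequency as in that lemma, and put $k=\sum_{\omega_a=\epsilon}k_\omega$. Then $|k|\les Z$ and $|k\cdot\gamma|\ges1/Z$, so $\theta=2^{-\rho}k\cdot\alpha$ lies in $\Theta(\alpha)$. The phase $2^{-\rho}\sum_\omega k_\omega\cdot P(x(y^\omega))$ is a polynomial of degree $D$ in the variable $y_a^\epsilon$, with leading coefficient $\theta q_a^D$. By part (b) and Lemma~\ref{weyl}, the mean of its exponential is $O(Y^{-\nu/8})=O(1/Z)$, as required.

We may therefore add $\sum_{a,\epsilon}w_a^\epsilon\mathbf v_{a,\epsilon}$ to $\mathbf z$ and average over all $w_a^\epsilon\in[W]$, at a cost $O(1/W)$. This adds $\gamma\sum_aw_a^{\omega_a}$ to the $\omega$-component. Now apply \eqref{box2} in the variables $w_a^\epsilon$, and then part (a). The right side of \eqref{step3} is at most
$$
\E_{\rm map}\,\E_yI_K\bigl(g;P(x(y))\bigr)+O(1/W)=\E_xI_K(g;P(x))+O(1/W).
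$$
Combining this with \eqref{step1}, \eqref{step2} and H\"older's inequality, we get
$$
S_0^{2^{K+1}}\ll\E\,\E_xI_{K+1}(G;P(x))+1/W.
$$
By \eqref{taylor}, $P(x)$ is within $O(N^{-1/20})$ of the vector $P(0)$ formed with $n+vx$ in place of $n$. Shifting $n$ by $vx$ changes its distribution by $O(H/\Delta)$. Hence
\begin{equation}\label{step4}
S_0^{2^{K+1}}\ll\E I_{K+1}(G;P(0))+1/W.
\end{equation}

\section{Proof of Proposition~\ref{prop3}: Gowers norm estimate}\label{s7}

We first remove from $G$ the factors with $j\notin\mathcal C$. Let $\mathcal A=\{j:\gamma_j\ne0\}$ and $\mathbf z=(P_j(0))_{j\in\mathcal A}$. For $j\in\mathcal A\setminus\mathcal C$ define $\mathbf v^{(j)}\in\R^{\mathcal A}$ as follows. If $\sigma_j\ne\sigma_1$, put
$$
v_i^{(j)}=\gamma_i\frac{\sigma_i-\sigma_j}{\sigma_1-\sigma_j}.
$$
Otherwise $\gamma_j/\gamma_1$ is irrational. Then choose a $\Q$-linear map $\tau$ from the rational span of the $\gamma_i$ to $\R$ with $\tau(\gamma_1)=\gamma_1$ and $\tau(\gamma_j)=0$, and put $v_i^{(j)}=\tau(\gamma_i)$. In both cases $v_j^{(j)}=0$, and $v_i^{(j)}=\gamma_i$ for all $i\in\mathcal C$.

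Suppose that $k\in\Z^{\mathcal A}$, $|k|\les Z$ and $k\cdot\mathbf v^{(j)}\ne0$. Then $\sum k_i\gamma_i$ and $\sum k_i\gamma_i\sigma_i$ are not both zero. Each of them is zero or at least $1/Q$ in absolute value: in (ii) and (iii) they are integers, and in (i) they belong to a finite set independent of $N$. So Lemma~\ref{exp}(a),(b) verifies the hypothesis of Lemma~\ref{flow} for $\mathbf z$ and $\mathbf v^{(j)}$, with $L=\Pi=2^\rho$.

By definition,
$$
I_{K+1}(G;P(0))=\E_{w^0,w^1}\prod_{j\in\mathcal A}\ \prod_{\omega\in\{0,1\}^{K+1}}\Psi\Bigl(z_j+\gamma_j\sum_aw_a^{\omega_a}\Bigr).
$$
In the mean of this expression, add $\sum_{j\in\mathcal A\setminus\mathcal C}w_j'\mathbf v^{(j)}$ to $\mathbf z$ and average over $w_j'\in[W]$. The cost is $O(1/W)$. The factor with index $j\notin\mathcal C$ does not depend on $w_j'$, while for $i\in\mathcal C$ the coordinate $z_i$ is shifted by $\gamma_i\sum_jw_j'$. We apply \eqref{box1} in the variables $w_j'$, if there are any, and then H\"older's inequality. With \eqref{step4} this gives
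\begin{equation}\label{step5}
S_0^{2^{K'}}\ll\E I_{K'}(G_{\mathcal C};P(0))+1/W,\qquad G_{\mathcal C}(z)=\prod_{j\in\mathcal C}\Psi(z_j),
\end{equation}
where $K'=K+1+|\mathcal A\setminus\mathcal C|$.

Let $T_\rho(y)=(-1)^{s(\floor y\bmod2^\rho)}$. For $j\in\mathcal C$ and $1\les i\les\rho$, the variable $2z_j/2^i$ has discrepancy $O(Q^{-1/2})$ modulo one, by Lemma~\ref{exp}(a). We may thus replace $\Psi$ by $T_\rho$ in \eqref{step5}, at a cost $O(\sum_{i=1}^\rho(1/L_i+Q^{-1/2}))=O(1/W)$. Moreover, $z_j=\gamma_j\beta$ for all $j\in\mathcal C$, where $\beta=z_1/\gamma_1$. So \eqref{goal} follows from the next lemma, which extends Konieczny's bound \cite{Kon} for the Gowers norms of $t(n)$ to products of dilates.

\begin{lemma}\label{gow}
Let $K\ges1$, and let $\gamma_j$, $j\in\mathcal C$, be a nonempty finite family of positive integers with distinct odd parts. There is $\eta>0$ such that, uniformly for real $\beta\ges0$ and $2\les W\les2^\rho$,
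$$
\E_{w^0,w^1\in[W]^K}\prod_{j\in\mathcal C}\ \prod_{\omega\in\{0,1\}^K}T_\rho\bigl(\gamma_j(\beta+l_\omega(w))\bigr)\ll W^{-\eta},\qquad l_\omega(w)=\sum_aw_a^{\omega_a}.
$$
\end{lemma}

\begin{proof}
We first find a vector $y$ of $2K$ nonnegative integers such that
\begin{equation}\label{odd}
\sum_{j,\omega}s\bigl(\gamma_jl_\omega(y)\bigr)\quad\text{is odd}.
\end{equation}
Let $\gamma_j'$ be the odd part of $\gamma_j$. The linear forms $\gamma_j'l_\omega$ are distinct. Hence they take distinct values $c_1>c_2>\cdots$ at some positive integer vector $y^*$ whose two coordinates with $a=1$ are odd and whose other coordinates are even. All $c_h$ are odd. Let $v_2$ be the $2$-adic valuation and put $F(z)=\sum_hs(c_hz)$. Since $s(n)-s(n-1)=1-v_2(n)$,
$$
F(z+1)-F(z)=\sum_h\sum_{i=1}^{c_h}\bigl(1-v_2(c_hz+i)\bigr).
$$
For large $k$ choose $z\ges0$ with $v_2(c_1z+1)=k$. If $(h,i)\ne(1,1)$, then $ic_1-c_h>0$ and $c_1(c_hz+i)\equiv ic_1-c_h\pmod{2^k}$. So $v_2(c_hz+i)$ does not depend on $k$. Thus $F(z+1)-F(z)$ is a constant minus $k$, and it is odd for a suitable $k$. Then $y=zy^*$ or $y=(z+1)y^*$ satisfies \eqref{odd}.

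Absorb $\floor\beta$ into $w_1^0$ and $w_1^1$. Now $0\les\beta<1$, and every variable runs over an interval of $\floor W$ positive integers. Put $\lambda=\floor{\frac12\log_2W}$. At a cost $O(W^{-1/2})$ we may assume that each interval is a union of intervals $[h2^\lambda,(h+1)2^\lambda)$. The lowest $\lambda$ digits of all variables are then uniform, independent of each other and independent of the higher digits.

Fix an integer $b$ such that $2^b$ exceeds all $\gamma_j(K+1)$ and all $\gamma_jl_\omega(y)$. Cut the lowest $\lambda$ positions into $\floor{\lambda/(2b)}$ blocks $[i,i+2b)$. Call such a block \textit{special} for $w$ if
$$
w=2^{i+2b}w^++\epsilon\,2^{i+b}y+w^-,\qquad\epsilon\in\{0,1\},
$$
for nonnegative integer vectors $w^+,w^-$ with $|w^-|<2^i$. In that case
$$
\gamma_j(\beta+l_\omega(w))=2^{i+2b}\gamma_jl_\omega(w^+)+\epsilon\,2^{i+b}\gamma_jl_\omega(y)+\gamma_j\bigl(\beta+l_\omega(w^-)\bigr),
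$$
and the three terms occupy disjoint ranges of digits. By \eqref{odd}, switching $\epsilon$ changes the sign of the product. Switching it in the lowest special block is an involution, so the vectors with a special block contribute zero. The other vectors have probability $(1-2^{1-4bK})^{\floor{\lambda/(2b)}}\ll W^{-\eta}$.
\end{proof}

\section{Proof of Proposition~\ref{prop3}: adjustment of the parameters}\label{s8}

The parameters are chosen in the following order. The constant $C_0$ comes from Lemma~\ref{bdry}, and $\kappa\les1/30$ comes from Lemma~\ref{exp}. Next, $H$ is the largest power of two with
$$
H^{(D+2)(4r(D+1)+2)}\les Q.
$$
This suffices for \eqref{taylor}, Lemma~\ref{exp} and \eqref{step1}. It also fixes an admissible $A$ in Proposition~\ref{prop2}, and hence $K$ and $Y=H^{\delta_1}\les H^{1/16}$. None of these depends on $W$. With $\nu$ from Lemma~\ref{weyl} in degree $D$, the remaining requirements follow from
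$$
(2Z+1)^r\les Y^{1/4},\qquad Z\les Y^{\nu/8},\qquad(W+i_1)^{C_0+1}\les Y^{1/2}.
$$
By \eqref{Z}, these hold for $W\les N^{\eta_3}$ and large $N$, if $\eta_3>0$ is small enough. In (ii) and (iii) we take $W\asymp N^{\eta_3}$. This establishes \eqref{goal}.

Finally, for any function $F$ with $|F|\les1$, any interval $I\subset(X,2X]$ and any $v\sim V$,
$$
\Bigl|\sum_{n\in I}F(n)\Bigr|\les\sum_{n\sim X}\bigl|\E_{x\in[H]}F(n+vx)\bigr|+O(XH/\Delta).
$$
Averaging over $v$, $m$ and $m'$ and using \eqref{goal} proves (iii). In (i), averaging over $v$ and a dyadic decomposition give the bound $O(NW^{-\eta_0})$ for each fixed $W$ and all large $N$. Letting $W\to\infty$ proves (i). Part (ii) is trivial for $m>V$. For $m\les V$ take $F(n)=\mathbf 1_{m\mid n}U(n)$ and average only over the $v$ divisible by $m$, which form a proportion $\gg1/m$. The sum is then $O(mNS_0+NH/\Delta)$. This proves (ii) and completes the proof of Proposition~\ref{prop3}.

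\begin{thebibliography}{99}
\bibitem{Ber} V.~Bergelson, Weakly mixing PET, \emph{Ergodic Theory Dynam. Systems} 7 (1987), 337--349.
\bibitem{BSZ} J.~Bourgain, P.~Sarnak and T.~Ziegler, Disjointness of Moebius from horocycle flows, in \emph{From Fourier analysis and number theory to Radon transforms and geometry}, Springer, 2013, 67--83.
\bibitem{DDMSS} J.-M.~Deshouillers, M.~Drmota, C.~M\"ullner, A.~Shubin and L.~Spiegelhofer, Synchronizing automatic sequences along Piatetski-Shapiro sequences, arXiv:2211.01422.
\bibitem{DMR} M.~Drmota, C.~Mauduit and J.~Rivat, Normality along squares, \emph{J. Eur. Math. Soc.} 21 (2019), 507--548.
\bibitem{DMRS} M.~Drmota, C.~Mauduit, J.~Rivat and L.~Spiegelhofer, M\"obius orthogonality of sequences with maximal entropy, \emph{J. Anal. Math.} 146 (2022), 531--548.
\bibitem{DR} M.~Drmota and J.~Rivat, Digital functions along squares of prime numbers, arXiv:2509.17474.
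\bibitem{Erd} P.~Erd\H os, Note on sequences of integers no one of which is divisible by any other, \emph{J. London Math. Soc.} 10 (1935), 126--128.
\bibitem{Gow} W.~T.~Gowers, A new proof of Szemer\'edi's theorem, \emph{Geom. Funct. Anal.} 11 (2001), 465--588.
\bibitem{GT10} B.~Green and T.~Tao, Linear equations in primes, \emph{Ann. of Math.} 171 (2010), 1753--1850.
\bibitem{GT12} B.~Green and T.~Tao, The quantitative behaviour of polynomial orbits on nilmanifolds, \emph{Ann. of Math.} 175 (2012), 465--540.
\bibitem{IK} H.~Iwaniec and E.~Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.
\bibitem{Kat} I.~K\'atai, A remark on a theorem of H.~Daboussi, \emph{Acta Math. Hungar.} 47 (1986), 223--225.
\bibitem{Kon} J.~Konieczny, Gowers norms for the Thue-Morse and Rudin-Shapiro sequences, \emph{Ann. Inst. Fourier} 69 (2019), 1897--1913.
\bibitem{MR09} C.~Mauduit and J.~Rivat, La somme des chiffres des carr\'es, \emph{Acta Math.} 203 (2009), 107--148.
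\bibitem{MR10} C.~Mauduit and J.~Rivat, Sur un probl\`eme de Gelfond: la somme des chiffres des nombres premiers, \emph{Ann. of Math.} 171 (2010), 1591--1646.
\bibitem{Mul} C.~M\"ullner, Automatic sequences fulfill the Sarnak conjecture, \emph{Duke Math. J.} 166 (2017), 3219--3290.
\bibitem{MSh} C.~M\"ullner and A.~Shubin, Prime numbers in several bases, arXiv:2612.37592.
\bibitem{MSp} C.~M\"ullner and L.~Spiegelhofer, Normality of the Thue-Morse sequence along Piatetski-Shapiro sequences, II, \emph{Israel J. Math.} 220 (2017), 691--738.
\bibitem{Shu} A.~Shubin, M\"obius orthogonality of the Thue-Morse sequence along Piatetski-Shapiro numbers, \emph{Studia Math.} 273 (2023), 201--238.
\bibitem{Sp20} L.~Spiegelhofer, The level of distribution of the Thue-Morse sequence, \emph{Compos. Math.} 156 (2020), 2560--2587.
\bibitem{Sp23} L.~Spiegelhofer, Thue-Morse along the sequence of cubes, arXiv:2308.09498.
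\bibitem{Tao} T.~Tao, The logarithmically averaged Chowla and Elliott conjectures for two-point correlations, \emph{Forum Math. Pi} 4 (2016), e8.
\bibitem{Tit} E.~C.~Titchmarsh, \emph{The theory of the Riemann zeta-function}, 2nd ed., Oxford Univ. Press, 1986.
\end{thebibliography}

\end{document}
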